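\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frr}{\mathfrak{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\bL}{\bar{\Lambda}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Finite Ribbon Categories and Exotic 2-Handlebodies}
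\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite unimodular ribbon category defines an invariant of 4-dimensional 2-handlebodies. A priori it is preserved only by handle moves of index at most 2, and in the non-semisimple case it can vanish on $S^2\times S^2$. Such invariants have therefore been proposed as tools against the Andrews--Curtis conjecture and for the detection of exotic smooth structures. We prove that, in every characteristic, they are diffeomorphism invariants. They are also homeomorphism invariants of simply connected handlebodies, and of all handlebodies under a mild condition on transparent objects. The same holds after renormalization by modified traces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies what the non-semisimple construction of De Renzi, Gainutdinov, Geer, Patureau-Mirand, and Runkel \cite{DGGPR} can see in dimension four. Those authors evaluate red and blue ribbon graphs in any finite unimodular ribbon category $\calC$. They obtain invariants of 3-manifolds when $\calC$ is twist non-degenerate, and TQFTs when $\calC$ is factorizable. Without either assumption, the evaluation can still be applied to Kirby diagrams. It then gives an invariant $J_\calC$ of \emph{2-handlebodies}, that is, of 4-manifolds built from a ball by attaching 1- and 2-handles \cite{BD21,CGHP}.

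Two features have made $J_\calC$ attractive. First, it was only known to be preserved by \emph{2-equivalence}, the relation generated by isotopies, handle slides, and creation or cancellation of pairs of 1- and 2-handles. It is conjectured that diffeomorphic 2-handlebodies need not be 2-equivalent \cite{Go91}, a problem closely tied to the Andrews--Curtis conjecture. Second, $J_\calC$ can vanish on punctured $S^2\times S^2$, so the usual stabilization argument does not prevent it from detecting exotic smooth structures. We show that neither feature gives it the hoped-for strength.

To state the result, call $(W,T)$ a \emph{decorated 2-handlebody} if $T$ is a $\calC$-colored ribbon graph in $\partial W$. The graph may be empty, and it may have ends on a fixed small ball in $\partial W$. In that case $J_\calC(W,T)$ is a morphism of $\calC$, to which any modified trace can be applied. Homeomorphisms of decorated 2-handlebodies are required to be smooth on the boundary and to match the graphs. An object of $\calC$ is \emph{transparent} if its double braiding with every object is trivial, and $\calE\subset\calC$ denotes the full subcategory of transparent objects.

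\begin{theorem}\label{T:main}
Let $\calC$ be a finite unimodular ribbon category over an algebraically closed field of any characteristic, and let $(W,T)$ and $(W',T')$ be decorated 2-handlebodies.
\begin{enumerate}
\item If they are diffeomorphic, then $J_\calC(W,T)=J_\calC(W',T')$.
\item If they are homeomorphic, then the same equality holds provided that $H_1(W;\Z/2)=0$, or the twist is trivial on $\calE$, or $\calE$ is unimodular.
\end{enumerate}
\end{theorem}

We do not know whether the proviso in (ii) can be removed. Theorem~\ref{T:stable} shows that, without it, the two invariants differ at most by the insertion of one knot colored by a transparent invertible object of order two.

\begin{corollary}\label{C:AC}
Let $\calC$ be as above.
\begin{enumerate}
\item If $W$ is contractible, then $J_\calC(W,T)$ depends only on $(\partial W,T)$. In particular, $J_\calC(W)=1$ if moreover $\partial W\cong S^3$.
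\item If $\calC$ is symmetric with trivial twist, then $J_\calC(W)$ depends only on the simple homotopy type of $W$.
\end{enumerate}
\end{corollary}

So these invariants do not distinguish Gompf's handlebodies \cite{Go91} from the 4-ball, and they do not detect corks. The invariants of 2-complexes in (ii) cannot disprove the Andrews--Curtis conjecture or its generalization to arbitrary groups. Our results say nothing about the truth of these conjectures, or about ribbon categories that are not finite.

\subsection{Previous results}

Quinn proposed to attack the Andrews--Curtis conjecture with invariants coming from tensor categories \cite{Qu95}. Bobtcheva and Messia defined invariants of 2-handlebodies from unimodular ribbon Hopf algebras \cite{BM03}, and Bobtcheva and Piergallini presented the category of 2-handlebodies algebraically \cite{BP12}. Beliakova and De Renzi extended the construction to all unimodular ribbon categories \cite{BD21}. Costantino, Geer, Ha\"ioun, and Patureau-Mirand added blue graphs and modified traces, and treated 3- and 4-handles under further hypotheses \cite{CGHP}.

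The negative results we know of concern special cases. Bobtcheva and Quinn studied certain semisimple invariants \cite{BQ05}, and Borovik, Lubotzky, and Myasnikov showed that finite groups cannot disprove the Andrews--Curtis conjecture \cite{BLM05}. For restricted quantum $\mathfrak{sl}_2$, the invariant reduces to refined invariants of the boundary \cite{BD22}. Reutter proved that semisimple 4-dimensional TQFTs do not detect exotic structures \cite{Re23}, see also \cite{RS22}. His argument rests on the invertibility of $S^2\times S^2$, which is the property that fails here.

Our proof borrows several ideas. The relation between the radical of the Hopf pairing and transparent objects goes back to Shimizu \cite{Sh19}. The view of a braided category as non-degenerate relative to its transparent objects appears in Kinnear's work \cite{Kin24}. Proposition~\ref{P:relators} uses the commutator criterion for simple homotopy equivalence of 2-complexes, see \cite{HM93}. Proposition~\ref{P:handles} is a variant of the calculus of Fenn and Rourke \cite{FR79}, with Hopf links in place of blow-ups.

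\subsection{Summary of the proof}

The argument has three parts.
\begin{enumerate}
\item In Section~\ref{S:algebra}, we write the integral that colors the 2-handles as a product $\Lambda=\delta\cdot\bL$. Here $\delta$ is the delta function at the identity of a finite group scheme internal to $\calE$, and $\bL$ is the integral of a non-degenerate quotient of the coend. We prove that the product of the delta functions of the relators of a presentation is controlled by its simple homotopy type.
\item In Section~\ref{S:invariants}, we color the 2-handles with $\bL$ alone. This is meaningful on the support of the delta functions. The resulting \emph{reduced invariant} is preserved by handle slides, and it is always invertible on $S^2\times S^2$. Pairing it with the delta functions gives back $J_\calC$.
\item In Section~\ref{S:topology}, we show that the reduced invariant is controlled by the stable diffeomorphism type. A homeomorphism preserves both this and the simple homotopy type.
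\end{enumerate}
We never use a fiber functor on $\calE$, which need not exist in positive characteristic \cite{BEO23}.

\subsection*{Conventions and notations}

Manifolds are compact and oriented, homeomorphisms preserve orientations, and links are framed. Throughout, $\calC$ is a strict finite unimodular ribbon category, with braiding $c$ and twist $\theta$. A dot denotes the product of morphisms or subobjects with values in an algebra. Transparent objects can be moved past other objects without ambiguity, and we omit the corresponding braidings from formulas.

\section{Transparent objects and integrals}\label{S:algebra}

\subsection{Coends}

Let $\calL=\int^{X}X^*\otimes X$, with structure morphisms $i_X$. We use the following data from \cite[Sec.~2]{DGGPR}: the Hopf algebra structure $(\mu,\eta,\Delta,\epsilon,S)$, the Hopf pairing $\omega$, the automorphism $\calT$ with $\calT i_X=i_X(\id\otimes\theta_X)$, and a two-sided integral $\Lambda:\one\to\calL$ and cointegral $\lambda:\calL\to\one$ with $\lambda\Lambda=\id$. They satisfy
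\begin{equation}\label{E:identities}
S\Lambda=\Lambda,\qquad \omega\, c^{-1}_{\calL,\calL}=\omega(S\otimes S),\qquad \epsilon\calT^{-1}\mu=\omega(\calT^{-1}\otimes\calT^{-1}).
\end{equation}
Every object has a natural coaction
\[
\rho_X=(\id_X\otimes i_X)(\mathrm{coev}_X\otimes\id_X):X\to X\otimes\calL,
\]
and $\Delta i_X=(i_X\otimes\id)(\id\otimes\rho_X)$. By the definition of $\omega$, the object $X$ is transparent if and only if
\begin{equation}\label{E:transparent}
(\id_X\otimes\omega)(\rho_X\otimes\id_\calL)=\id_X\otimes\epsilon.
\end{equation}

We also use the theory of integrals for an arbitrary Hopf algebra in $\calC$, see \cite[Sec.~4.2]{KL01}. The left integrals form an invertible subobject, and dually for cointegrals. A non-zero integral and a non-zero cointegral pair non-trivially. The coproduct of a non-zero integral is a non-degenerate copairing.

\subsection{The transparent part of the coend}

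The category $\calE$ is a finite symmetric tensor category, closed under subquotients in $\calC$. Let $\calO\subset\calL$ be the sum of the images of the morphisms $i_E$ with $E\in\calE$. The defining formulas for the structure of $\calL$ show that $\calO$ is a transparent, central Hopf subalgebra. Let $\calO^+$ be the kernel of its counit, and let
\[
\delta:D\to\calO
\]
be the inclusion of the annihilator of $\calO^+$. This is the integral of $\calO$, so $D$ is invertible and transparent. Define a group-like element $\chi:\one\to\calO$ by $\rho_D=\id_D\otimes\chi$.

If $B$ is a commutative algebra in $\calE$, the algebra morphisms $\calO\to B$ form a group $G(B)$ under convolution, with identity $e=\eta\epsilon$. On $\calE$, the twist is multiplicative and satisfies $\theta^2=\id$. Hence $\epsilon\calT|_\calO$ is an element of $G(\one)$ of order at most two. It is central in every $G(B)$, because $(\id\otimes\epsilon\calT)\Delta=\calT=(\epsilon\calT\otimes\id)\Delta$.

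Let $F_n$ be the free group on $x_1,\dots,x_n$, and set
\[
\hat F_n=F_n\times\langle z\mid z^2\rangle,\qquad B_n=\calO^{\otimes n}.
\]
We define a homomorphism $\hat F_n\to G(B_n)$, $w\mapsto w^*$, by sending $x_i$ to the inclusion of the $i$th factor and $z$ to $\epsilon\calT|_\calO$. For a tuple $r=(r_1,\dots,r_m)$ in $\hat F_n$, let $I_r\subset B_n$ be the ideal generated by all $r_j^*(\calO^+)$. It is the smallest ideal modulo which every $r_j^*$ equals $e$, so it depends only on the normal closure of $r$. Set
\[
\delta_r=(r_1^*\delta)\cdots(r_m^*\delta):D^{\otimes m}\to B_n.
\]
The image of $\delta_r$ lies in the annihilator $\Ann(I_r)$.

\begin{lemma}\label{L:Nielsen}
Multiplying $r_i$ on either side by a conjugate of $r_j^{\pm1}$, with $j\neq i$, does not change $\delta_r$. Replacing $r_i$ by $w^{-1}r_iw$ multiplies $\delta_r$ by $w^*\chi$.
\end{lemma}

\begin{proof}
In the first case, the old and the new $r_i^*$ agree modulo the ideal generated by $r_j^*(\calO^+)$, and this ideal annihilates the factor $r_j^*\delta$. For the second case, compute $\rho_\calO i_E$ from the coaction on $E^*\otimes E$. This shows that $\rho_\calO$ is the adjoint coaction $o\mapsto o_{(2)}\otimes S(o_{(1)})o_{(3)}$. Therefore $(w^{-1}r_iw)^*=\mu(r_i^*\otimes w^*)\rho_\calO$, and $\rho_\calO\delta=\delta\otimes\chi$ by naturality.
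\end{proof}

\subsection{Factorization of the integral}

Since $\calO$ is central, $\calK=\calL/\calO^+\calL$ is a quotient Hopf algebra of $\calL$.

\begin{proposition}\label{P:factorization}
Multiplication by $\delta$ induces an isomorphism from $D\otimes\calK$ onto the annihilator of $\calO^+$ in $\calL$. Consequently there is a unique morphism $\bL:D^*\to\calK$ with
\[
\Lambda=(\delta\cdot\bL)\circ\mathrm{coev}_D,
\]
and it is a two-sided integral of $\calK$.
\end{proposition}

\begin{proof}
The $\calL$-modules in $\calC$ form a finite tensor category, and so do the $\calO$-modules. Every $\calO$-module $M$ is a quotient of $\calO\otimes M\subset\calL\otimes M$, so restriction is a surjective tensor functor. Such functors preserve projective objects \cite[Thm.~6.1.16]{EGNO}. Hence $\calL\otimes P$ is a projective $\calO$-module for every projective $P\in\calC$.

For an $\calO$-module $M$, multiplication by $\delta$ maps $D\otimes(M/\calO^+M)$ to the annihilator of $\calO^+$ in $M$. This map is an isomorphism for $M=\calO\otimes P$. It is therefore an isomorphism for every projective module, in particular for $\calL\otimes P$. Tensoring with a non-zero $P$ is exact and faithful, so the first claim follows. The second follows because $\calO^+\Lambda=0$ and because the isomorphism is a map of $\calL$-bimodules.
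\end{proof}

\begin{proposition}\label{P:nondegenerate}
The pairing $\omega$ descends to a non-degenerate pairing on $\calK$, and
\[
\zeta=\omega(\bL\otimes\bL):D^*\otimes D^*\to\one
\]
is an isomorphism.
\end{proposition}

\begin{proof}
The left and right radicals of $\omega$ coincide by \eqref{E:identities}, and they form a Hopf ideal $\frr$. It contains $\calO^+$, hence $\calO^+\calL$. We prove the opposite inclusion.

Choose a non-zero left cointegral of $\calL/\frr$, with values in an invertible object $D'$, and let $\lambda':\calL\to D'$ be its pull-back. By the cointegral property, $(\id\otimes\lambda')\rho_X$ takes values in $E\otimes D'$, where $E\subset X$ is the largest subobject on which $\calL/\frr$ coacts trivially. The object $E$ is transparent by \eqref{E:transparent}. By dinaturality, $i_X$ maps $X^*\otimes E$ into $\calO$. Hence $(\id\otimes\lambda')\Delta$ takes values in $\calO\otimes D'$. In particular, we obtain
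\[
x=(\id\otimes\lambda')\Delta\Lambda:\one\to\calO\otimes D',
\]
which is non-zero because $\Delta\Lambda$ is non-degenerate.

In the braided tensor product algebra $\calL\otimes\calL$ we have $\Delta(h)\cdot\Delta\Lambda=\epsilon(h)\Delta\Lambda$. It follows that
\[
(S(h)\otimes1)\cdot\Delta\Lambda=(S(h_{(1)})\otimes1)\cdot\Delta(h_{(2)})\cdot\Delta\Lambda=(1\otimes h)\cdot\Delta\Lambda,
\]
as morphisms $\calL\to\calL\otimes\calL$. On $\frr$, the right-hand side takes values in $\calL\otimes\frr$. Applying $\id\otimes\lambda'$ and using $S(\frr)=\frr$, we get $\frr\cdot x=0$. In particular $\calO^+\cdot x=0$, so the image of the mate $D'^*\to\calO$ of $x$ is the simple object $\delta(D)$. Thus $\frr\cdot\delta=0$, and Proposition~\ref{P:factorization} gives $\frr\subset\calO^+\calL$.

Now $\omega$ is a non-degenerate Hopf pairing on $\calK$. So $\omega(\bL\otimes-)$ is a non-zero cointegral, and it pairs non-trivially with $\bL$.
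\end{proof}

\begin{lemma}\label{L:signs}
We have $D\otimes D\cong\one$, $c_{D,D}=\id$, $\theta_D=\id$, $S\delta=\delta$, and $S\bL=\bL$. If the twist is trivial on $\calE$, or if $\calE$ is unimodular, then $D\cong\one$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{P:nondegenerate}. Since $\calO$ is commutative, its antipode is an involution, so $S\delta=s\delta$ with $s=\pm1$. Then $S\Lambda=\Lambda$ gives $S\bL=s\bL$. Evaluating the second identity of \eqref{E:identities} on $\bL\otimes\bL$ gives $c_{D,D}=s^2\id=\id$. By Lemma~\ref{L:Nielsen}, the moves
\[
(x_1,x_2)\to(x_1x_2,x_2)\to(x_1x_2,x_1^{-1})\to(x_2,x_1^{-1})
\]
preserve $\delta_r$. Hence $\delta\otimes\delta=s\,(\delta\otimes\delta)c_{D,D}$, and $s=1$. For $E\in\calE$ we have $\theta_\calO i_E=i_E(\id\otimes\theta_E^2)=i_E$, so $\theta_D=\id$.

If the twist is trivial on $\calE$, then $\calT$ is $\calO$-linear and descends to $\calK$. By \eqref{E:identities} and Proposition~\ref{P:nondegenerate}, the pairing $\epsilon\calT^{-1}\mu$ is non-degenerate on $\calK$. Its value on $\bL\otimes-$ is $(\epsilon\calT^{-1}\bL)\otimes\epsilon$, so $\epsilon\calT^{-1}\bL:D^*\to\one$ is non-zero. Finally, $\calO$ is the coend of $\calE$ by \cite{Sh19}, and the coend of a unimodular category has an integral with source $\one$.
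\end{proof}

\subsection{Relators}

Let $\hat N$ be the normal closure of a tuple $r$ in $\hat F_n$, let $N$ be its image in $F_n$, and let $\pi=F_n/N$. We write $[r]$ for the column of classes of the $r_j$ in the $\Z\pi$-module $N/[N,N]$.

The map $w\mapsto w^*\chi$ is multiplicative. By Lemma~\ref{L:signs}, it is trivial on squares and on $z$. Modulo $I_r$, it is also trivial on $\hat N$. So it defines an action of $H_1(\pi;\Z/2)$ on $\Ann(I_r)$, which we denote by $a\mapsto\chi(a)$.

Call $A\in\mathrm{GL}_m(\Z\pi)$ \emph{simple} if its class in the Whitehead group vanishes. The determinant of the image of a simple matrix over $\Z[H_1(\pi;\Z/2)]$ is, up to sign, a group element. We denote this element by $|A|$.

\begin{proposition}\label{P:relators}
Let $r$ and $r'$ be $m$-tuples in $\hat F_n$ with the same normal closure. If $[r']=A[r]$ for a simple matrix $A$, then $\delta_{r'}=\chi(|A|)\,\delta_r$.
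\end{proposition}

We first prove a lemma in commutative algebra.

\begin{lemma}\label{L:square}
Let $R$ be a commutative Hopf algebra in $\calE$ with augmentation ideal $\frm$, and let $\phi,\phi':R\to B$ be morphisms of commutative algebras in $\calE$. Suppose that $\phi(\frm)$ and $\phi'(\frm)$ generate the same ideal $I$, and that $\phi\equiv\phi'$ modulo $I^2$. Then $\phi$ and $\phi'$ agree on $\Ann(\frm)$.
\end{lemma}

\begin{proof}
An algebra in a finite tensor category with no non-zero nilpotent ideal is a finite product of simple algebras \cite{CST25}. Apply this to the quotient of $R$ by its largest nilpotent ideal. The counit is the projection onto one of the factors. So there is an ideal $\frn$ such that $\frm+\frn=R$ and $\frm\frn$ is nilpotent. By the Chinese remainder theorem, there is an idempotent $p:\one\to R$ such that $p\frm$ is nilpotent and $\frm^k=(1-p)R$ for large $k$.

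The ideal $I^k$ is generated by the idempotent $1-\phi(p)$, and also by $1-\phi'(p)$. Hence $\phi(p)=\phi'(p)$. Since $\Ann(\frm)\subset pR$, we can replace $R$ by $pR$ and $B$ by $\phi(p)B$. Then $\frm$ is nilpotent, say $\frm^d\neq0=\frm^{d+1}$. The object $\Ann(\frm)$ is simple, being the object of integrals of the original Hopf algebra, so it equals $\frm^d$. The difference $\phi-\phi'$ kills the unit and maps $\frm$ into $I^2$. It therefore maps $\frm^d$ into $I^{d+1}=\phi(\frm^{d+1})B=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:relators}]
Adding a new generator, and appending it to both $r$ and $r'$, tensors $\delta_r$ and $\delta_{r'}$ with $\delta$ and replaces $A$ by $A\oplus1$. So we may assume that $A$ is a product of elementary matrices and of diagonal matrices with entries in $\pm\pi$. Each factor is realized by the moves of Lemma~\ref{L:Nielsen} and by inversions, and inversions preserve $\delta_r$ because $S\delta=\delta$. After performing these moves on $r$, it remains to treat the case $A=1$.

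Write $I=I_r=I_{r'}$. If $I=B_n$, then $\delta_r=\delta_{r'}=0$, so suppose $I\neq B_n$. If $z\in\hat N$, then $z^*=e$, since otherwise $z^*(\calO^+)$ would contain the unit. Now $r_j'r_j^{-1}$ belongs to $\hat N$ and projects into $[N,N]$. So it belongs to $[\hat N,\hat N]$, up to a factor $z$ that can occur only if $z\in\hat N$. In either case, its image in $G(B_n)$ is a product of commutators of elements that are congruent to $e$ modulo $I$. Such elements commute modulo $I^2$, because $(e+u)(e+u')\equiv e+u+u'$ when $u$ and $u'$ take values in $I$. Hence $r_j'^*\equiv r_j^*$ modulo $I^2$. We conclude by applying Lemma~\ref{L:square} to $R=\calO^{\otimes m}$, $\phi=r_1^*\cdots r_m^*$, and $\phi'=r_1'^*\cdots r_m'^*$.
\end{proof}

\section{Invariants of 2-handlebodies}\label{S:invariants}

\subsection{Kirby diagrams}

A 2-handlebody $W$ is obtained from a 1-handlebody $W_1$ with $n$ handles by attaching 2-handles along a link $L=c_1\cup\dots\cup c_m$ in $\partial W_1$. As usual, the 1-handles are drawn as dotted circles. We fix a ball $B_0\subset\partial W_1$ disjoint from $L$, which we draw at the bottom of diagrams, and which all maps are required to fix. A decoration $T$ may have ends on $\partial B_0$, and we let $V$ be the tensor product of their colors.

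A colored ribbon graph in $\partial W_1$ is evaluated by the Reshetikhin--Turaev functor, after replacing each dotted circle by the coupon
\[
\lambda_X=(\id_X\otimes\lambda)\rho_X,
\]
where $X$ is the tensor product of the strands through its disc. This endomorphism is natural, self-dual, and factors through a sum of copies of $\one$. These properties make the evaluation invariant under isotopy in $\partial W_1$ and under slides of 1-handles \cite{BD21,CGHP}.

A \emph{tether} for a component of $L$ is a band joining it to $B_0$. Cutting an oriented link open along disjoint tethers gives a bottom tangle. Coloring its arcs with arbitrary objects, and using the universal property of $\calL$ as in \cite[Sec.~3.1]{DGGPR}, we obtain a morphism $f_{L,T}:\calL^{\otimes m}\otimes V\to\one$. By definition,
\[
J_\calC(W,T)=f_{L,T}\circ(\Lambda^{\otimes m}\otimes\id_V).
\]
This is an invariant of 2-equivalence \cite{BD21,CGHP}. The renormalized invariants of closed graphs are obtained from it by cutting an edge open and applying a modified trace.

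\subsection{Transparent strands}

Tethered knots in $\partial W_1$, modulo isotopy and crossing changes, form a group under concatenation. It is $\hat F_n$, where $x_i$ is a 0-framed meridian of the $i$th dotted circle and $z$ is a $+1$-framed unknot. We write $[c]$ for the class of a tethered knot $c$. For the tuple $r=([c_1],\dots,[c_m])$, we write $I_L=I_r$ and $\delta_L=\delta_r$. The group $\pi$ associated with $r$ is $\pi_1(W)$.

Add $n$ tethered knots of classes $x_1,\dots,x_n$ to the diagram, and restrict their arguments to $\calO$. This gives a morphism
\[
g_{L,T}:B_n\otimes\calL^{\otimes m}\otimes V\to\one,
\]
which recovers $f_{L,T}$ on the unit of $B_n$.

\begin{lemma}\label{L:holonomy}
Let $c$ be one more tethered knot. Evaluating $g_{L\cup c,T}$ with $o\in\calO$ in the argument of $c$ is the same as evaluating $g_{L,T}$ after multiplying the argument in $B_n$ by $[c]^*o$.
\end{lemma}

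\begin{proof}
It is enough to compare the two sides when $c$ and the $n$ auxiliary knots are colored by transparent objects. Crossing changes involving these knots then have no effect. So we may replace $c$ by a concatenation of parallel copies of the auxiliary knots and of their reverses, together with a kink if $z$ occurs in $[c]$. By the definitions of the structure morphisms of $\calL$, concatenation corresponds to $\Delta$, reversal to $S$, a kink to $\calT$, and parallel copies to $\mu$. The resulting composite is the convolution product defining $[c]^*$, followed by multiplication in $B_n$.
\end{proof}

Multiplication in the $j$th copy of $\calL$ corresponds to adding a parallel copy of $c_j$. Lemma~\ref{L:holonomy} therefore gives
\begin{equation}\label{E:balanced}
g_{L,T}(b;\dots,o\cdot h_j,\dots)=g_{L,T}(b\cdot[c_j]^*o;\dots,h_j,\dots)
\end{equation}
for $o\in\calO$.

\subsection{The reduced invariant}

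By \eqref{E:balanced}, the restriction of $g_{L,T}$ to $\Ann(I_L)\subset B_n$ vanishes on $\calO^+\calL$ in each of its $m$ arguments. So it descends to $\calK^{\otimes m}$, and we can evaluate it on $\bL^{\otimes m}$. The result is the \emph{reduced invariant}
\[
\nu_{L,T}:\Ann(I_L)\otimes(D^*)^{\otimes m}\otimes V\to\one.
\]

\begin{proposition}\label{P:pairing}
$J_\calC(W,T)$ is obtained by evaluating $\nu_{L,T}$ on $\delta_L$ and joining each copy of $D$ to a copy of $D^*$ by a coevaluation.
\end{proposition}

\begin{proof}
Equation \eqref{E:balanced} gives
\[
g_{L,T}(1;\delta\cdot h_1,\dots,\delta\cdot h_m)=g_{L,T}(\delta_L;h_1,\dots,h_m).
\]
Both sides descend to $\calK^{\otimes m}$. Evaluate them on $\bL^{\otimes m}$ and use Proposition~\ref{P:factorization}.
\end{proof}

We abbreviate this formula as $J_\calC(W,T)=\nu_{L,T}(\delta_L)$. The order of the copies of $D$ is irrelevant, since $c_{D,D}=\id$. Let $H_k$ denote the split union of $k$ Hopf links with 0-framed components, tethered inside a ball. Adding $H_k$ to $L$ replaces $W$ by $W\#k(S^2\times S^2)$.

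\begin{proposition}\label{P:moves}
The following moves preserve the normal closure of the classes $[c_j]$, and they act on $\nu_{L,T}$ as indicated.
\begin{enumerate}
\item Isotopy, reordering of the components, and reversal of a component do not change $\nu_{L,T}$.
\item Changing one tether by a loop of class $a\in H_1(W;\Z/2)$ precomposes $\nu_{L,T}$ with $\chi(a)$.
\item Sliding an edge of $T$ or a component of $L$ over another component, while keeping the tethers, does not change $\nu_{L,T}$.
\item Adding $H_k$ tensors $\nu_{L,T}$ with $\zeta^{\otimes k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The moves change the classes $[c_j]$ by inversion, conjugation, and multiplication by conjugates of one another, or they add trivial classes. This proves the first claim.

(i) Reordering and reversal precompose $g_{L,T}$ with braidings and antipodes. These fix $\bL^{\otimes m}$ by Lemma~\ref{L:signs}.

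(ii) Up to isotopy, the new tether of $c_j$ runs along a tethered knot $\gamma$ and then follows the old one. If $c_j$ is colored by $X$, then $\gamma$ is colored by $X^*\otimes X$. By naturality of $\rho$, the new morphism is $g_{L\cup\gamma,T}$ precomposed with $\rho_\calL$ in the $j$th argument. On $\Ann(I_L)$, the morphism $g_{L\cup\gamma,T}$ descends to $\calK$ in the arguments of $L$, by \eqref{E:balanced}. Naturality also gives $\rho_\calK\bL=\bL\otimes\chi$, since $D^*\cong D$. So the argument of $\gamma$ is evaluated on $\chi$, and Lemma~\ref{L:holonomy} applies.

(iii) Suppose that a strand colored by $X$ slides over $c_j$. Applying (ii) before and after the slide, we may assume that the band of the slide follows the tether of $c_j$. Pull the strand along the band down to $B_0$ and cut it there. This gives a graph $T_1$ with two more ends. As in \cite[App.~A.2]{DGGPR}, the diagram after the slide is obtained from $g_{L,T_1}$ by multiplying the $j$th argument by $i_X$ and closing up the ends. The diagram before the slide is obtained in the same way, with $\epsilon i_X$ in place of $i_X$. On $\Ann(I_L)$, the morphism $g_{L,T_1}$ descends to $\calK$ in this argument, and $\bL\cdot i_X=\bL\,\epsilon i_X$. So the two evaluations agree. For the slide of a component of $L$, apply this to every color $X$ of that component.

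(iv) The bottom tangle of a Hopf link represents $\omega$.
\end{proof}

\section{Topological invariance}\label{S:topology}

\subsection{Diffeomorphisms}

A diffeomorphism between 2-handlebodies may require 3-handles in order to be realized by handle moves. The next statement trades these for Hopf links. As before, $r$ and $r'$ denote the tuples of classes of the tethered attaching links $L$ and $L'$.

\begin{proposition}\label{P:handles}
Let $\Phi:(W,T)\to(W',T')$ be a diffeomorphism of decorated 2-handlebodies. After creating pairs of 1- and 2-handles and sliding 1-handles, we can arrange that $W_1=W_1'$, that this identification induces $\Phi_*$ on fundamental groups, and that the following hold for some $k\geq0$ and some $a\in H_1(W;\Z/2)$.
\begin{enumerate}
\item Moves (i)--(iii) of Proposition~\ref{P:moves} turn $(L\cup H_k,T)$ into $(L'\cup H_k,T')$, and the changes of tethers add up to $a$.
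\item There is a simple matrix $A$ with $[r']=A[r]$ and $|A|=a$.
\end{enumerate}
\end{proposition}

The proof is purely topological, and it is given in Appendix~\ref{A:proof}.

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
The preliminary moves of Proposition~\ref{P:handles} are 2-equivalences, so they preserve $J_\calC$. By Proposition~\ref{P:moves}, the tuples $r$ and $r'$ have the same normal closure, and
\[
\nu_{L',T'}\otimes\zeta^{\otimes k}=(\nu_{L,T}\circ\chi(a))\otimes\zeta^{\otimes k}.
\]
Since $\zeta$ is invertible, we get $\nu_{L',T'}=\nu_{L,T}\circ\chi(a)$. Proposition~\ref{P:relators} gives $\delta_{L'}=\chi(a)\delta_L$. As $\chi(a)^2=1$, Proposition~\ref{P:pairing} yields
\[
J_\calC(W',T')=\nu_{L',T'}(\delta_{L'})=\nu_{L,T}(\delta_L)=J_\calC(W,T).\qedhere
\]
\end{proof}

\subsection{Homeomorphisms}

\begin{theorem}\label{T:stable}
Let $(W,T)$ and $(W',T')$ be decorated 2-handlebodies. Suppose that there are a diffeomorphism
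\[
\Phi:(W\#l(S^2\times S^2),T)\to(W'\#l(S^2\times S^2),T')
\]
and a simple homotopy equivalence $h:W\to W'$ that induce the same isomorphism of fundamental groups, up to conjugation. Then
\[
J_\calC(W',T')=J_\calC(W,T\cup\alpha),
\]
where $\alpha$ is a knot colored by $D$. The right-hand side depends on $\alpha$ only through its class in $H_1(W;\Z/2)$.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{P:handles} to $\Phi$. The preliminary moves do not involve the $l$ split Hopf links, so they are 2-equivalences of $W$ and $W'$. As in the previous proof, $r$ and $r'$ have the same normal closure and $\nu_{L',T'}=\nu_{L,T}\circ\chi(a)$ for some $a$.

The spines of $W$ and $W'$ now have the same 1-skeleton. By the assumption on fundamental groups, $h^{-1}$ is homotopic to a cellular map that is the identity on this 1-skeleton. On the chain complexes $C_*$ of the universal covers, this map is a chain equivalence which is the identity on $C_0$ and $C_1$. It is therefore an isomorphism on $C_2$. Its matrix $A$ represents the Whitehead torsion, so it is simple. The kernel of $C_1\to C_0$ is $N/[N,N]$, and the boundary of a 2-cell is the class of its relator. Hence $[r']=A[r]$.

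Propositions~\ref{P:relators} and~\ref{P:pairing} now give
\[
J_\calC(W',T')=\nu_{L,T}\bigl(\chi(a+|A|)\,\delta_L\bigr).
\]
The object $D$ has dimension one by Lemma~\ref{L:signs}, so coloring a knot by $D$ amounts to evaluating its argument on $\chi$. By Lemma~\ref{L:holonomy}, the last expression equals $J_\calC(W,T\cup\alpha)$ for any knot $\alpha$ of class $a+|A|$.
\end{proof}

We use two classical facts about a homeomorphism $h:W\to W'$ of oriented smooth 4-manifolds which is smooth on the boundary. First, $h$ is a simple homotopy equivalence \cite{Ch74}. Second, for some $l$ there is a diffeomorphism $W\#l(S^2\times S^2)\to W'\#l(S^2\times S^2)$ that agrees with $h$ on the boundary and, up to conjugation, on fundamental groups.

The second fact is Gompf's theorem \cite{Go84}, in the form provided by Kreck's stable classification. Indeed, by \cite[Thm.~2]{Kr99}, it suffices to find a smooth bordism relative to the boundary over the normal 1-type. The mapping cylinder $Z$ of $h$ is a topological one. The only obstruction to smoothing it relative to $\partial Z$ lies in $H^4(Z,\partial Z;\Z/2)\cong H_1(Z;\Z/2)$. It is removed by summing $Z$, along a circle representing this class, with the product of $S^1$ and Freedman's $E_8$-manifold \cite{FQ90}.

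\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
By these two facts, Theorem~\ref{T:stable} applies. The knot $\alpha$ has no effect if $H_1(W;\Z/2)=0$. Under either of the other two assumptions, $D\cong\one$ by Lemma~\ref{L:signs}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{C:AC}]
A diffeomorphism between the boundaries of two contractible 4-manifolds extends to a homeomorphism \cite[Ch.~11]{FQ90}. So (i) follows from Theorem~\ref{T:main}(ii).

In case (ii) we have $\calO=\calL$, $\calK=\one$, and $z^*=e$. We may take $D=\one$, $\delta=\Lambda$, and $\bL=\eta$. Coloring a component with $\eta$ erases it, so $J_\calC(W)=g_{\varnothing,\varnothing}\circ\delta_r$. This does not depend on the framings, so we may assume that $r$ lies in $F_n$. Given a simple homotopy equivalence $W\to W'$, add to each presentation the generators of the other, together with relators expressing them in terms of the old generators. These changes are 2-equivalences. Afterwards the two presentations have the same generators and the same normal closure. The proof of Theorem~\ref{T:stable} then provides a simple matrix $A$ with $[r']=A[r]$, and Proposition~\ref{P:relators} gives $\delta_{r'}=\delta_r$.
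\end{proof}

\begin{remark}
Proposition~\ref{P:factorization} shows that a 0-framed red meridian acts by $(\epsilon\delta)\,\omega(\bL\otimes-)$, and that $J_\calC$ takes the value $(\epsilon\delta)^2\zeta$ on punctured $S^2\times S^2$. The extension of $J_\calC$ to closed 4-manifolds in \cite{CGHP} requires this meridian to be non-zero. Whenever that extension exists, its value on $S^2\times S^2$ is therefore invertible, and the usual stabilization argument applies to it. That argument says nothing when $\epsilon\delta=0$, as happens for the symmetric category of modules over an exterior superalgebra on two odd generators. Theorem~\ref{T:main} covers both cases.
\end{remark}

\appendix

\section{Proof of Proposition~\ref{P:handles}}\label{A:proof}

We regard $\Phi$ as giving two handle decompositions of one manifold, relative to $B_0$.

\emph{Cerf theory.} Any two such decompositions are related by isotopies, handle slides, and births and deaths of cancelling pairs. Handles of index 0 and 4 can be avoided, all births can be performed first, and all deaths last. See \cite{Ce70}, \cite{Ki78}, and \cite[Thm.~4.2.12]{GS99}. So, after adding cancelling pairs of 1- and 2-handles and of 2- and 3-handles to both decompositions, only isotopies and slides are needed.

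We absorb the new pairs of 1- and 2-handles into $W$ and $W'$, and we perform the moves on 1-handles. Then $W_1=W_1'$, compatibly with $\Phi_*$. The new pairs of 2- and 3-handles add a split 0-framed unlink $U=u_1\cup\dots\cup u_k$ to $L$, and a similar unlink $U'$ to $L'$. Let $M$ be the boundary of the union of $W_1$ with all the 2-handles. The $i$th 3-handle is attached along the sphere $S_i\subset M$ obtained by capping off the disc bounded by $u_i$. We define $S_i'$ in the same way.

The remaining moves are of two kinds. Isotopies and slides of 2-handles turn $L\cup U$ into $L'\cup U'$. Isotopies and slides of spheres in $M$ turn the $S_i$ into the $S_i'$. We carry $T$ along, keeping it disjoint from the spheres. At the end, its image in $\partial W'$ is isotopic to $T'$. By general position, this isotopy misses the balls created by the 3-handles, so it takes place in $M$ away from the spheres. Thus we may assume that $T$ is carried to $T'$. Recall that any isotopy of a graph or of a link in $M$ is realized in the diagram by isotopies and by slides over the 2-handles.

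\emph{Dual curves.} Let $m_i$ be a 0-framed meridian of $u_i$, and write $Y=m_1\cup\dots\cup m_k$. Then $U\cup Y=H_k$. The curve $m_i$ meets $S_i$ once and misses the other spheres. We carry $Y$ through all the moves while maintaining this property.

Isotopies and slides of 2-handles preserve it. When $S_i$ slides over $S_j$, it is tubed to a parallel copy of $S_j$, and so it acquires one intersection with $m_j$. We remove this intersection by sliding $m_j$ over $m_i$ along an arc in the new sphere that joins the two intersection points. No other intersection is created, because $m_i$ misses all the other spheres.

In this way, isotopies and slides turn $(L\cup H_k,T)$ into $(L'\cup U'\cup Y',T')$. Here the component $m_i'$ of $Y'$ meets $S_i'$ once and misses the other spheres. In the diagram, $u_i'$ is therefore a 0-framed meridian of $m_i'$ whose disc meets nothing else.

\emph{Splitting off Hopf links.} Slides preserve normal closures in $\hat F_n$, and the components of $U$, $U'$, and $Y$ have trivial classes. So $L$, $L'$, and $L'\cup U'\cup Y'$ all determine the same normal subgroup. In particular, $[m_i']$ is a product of conjugates of the classes of components of $L'$ and of their inverses. Sliding $m_i'$ over these components, we make $[m_i']$ trivial.

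Now $m_i'$ can be turned into a small 0-framed unknot by isotopy and crossing changes, relative to the short arc that passes through $u_i'$. The crossing changes may involve $m_i'$ itself, other components, or $T'$. Each of them is realized by sliding the other strand over the meridian $u_i'$. Doing this for every $i$ gives $(L'\cup H_k,T')$, up to orientations, order, and tethers.

\emph{Tethers.} Only the classes of tethers in $\pi=\pi_1(W)$ matter. Carry the tethers of $L\cup U$ through the moves. At the end, they differ from the chosen tethers of $L'\cup U'$ by loops. Let $a_2\in H_1(W;\Z/2)$ be the sum of the classes of these loops.

Let the tether of $m_i$ end at the point $m_i\cap S_i$, and use it also as a tether for the $i$th 3-handle. This intersection point survives all the moves above. At the end, these tethers differ from the standard ones by loops, whose classes add up to some $a_3$. So (i) holds with $a=a_2+a_3$.

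Let $C_2$ and $C_3$ be the free $\Z\pi$-modules on the tethered 2- and 3-handles. Let $A_2$ and $A_3$ express the bases coming from $W'$ in terms of those coming from $W$. Slides change these bases by elementary matrices, while changes of orientations, order, and tethers change them by monomial matrices. Hence $A_2$ and $A_3$ are simple, with $|A_2|=a_2$ and $|A_3|=a_3$.

The differential $C_3\to C_2$ sends the first basis of $C_3$ to the components of $U$, and the second to the components of $U'$. So $A_2$ is block triangular, with diagonal blocks $A_3$ and some matrix $A$. It follows that $A$ is simple and that $|A|=a_2+a_3=a$. Finally, the differential $C_2\to C_1$ kills $U$ and $U'$, and it sends the other 2-handles to the classes of their relators. This gives $[r']=A[r]$, and proves (ii).\qed

\end{document}
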